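# Imploded moduli spaces and the algebra of conformal blocks, for every simple group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hurtubise and Jeffrey identified the space of flat SU(2)-bundles with weighted frames with a complex projective variety. Hurtubise, Jeffrey and Sjamaar extended this to SU(N). We prove the correspondence for every simple simply connected compact group and in every genus. The variety is Proj of the algebra of conformal blocks, and the homeomorphism is given by an explicit formula. We also show that this algebra is finitely generated for every simple Lie algebra and every stable pointed curve, as conjectured by Moon and Yoo.

## 1. Introduction

### Notation

Let $K$ be compact, simple and simply connected, with maximal torus $T$. Let $G\supset H$ be their complexifications and $B=HU$ a Borel subgroup. Put $\mathfrak a=X_*(H)\otimes\mathbb R\subset\operatorname{Lie}H$. We identify $\mathfrak a$ with $\mathfrak a^*$ by the invariant inner product for which the highest root satisfies $(\theta,\theta)=2$.

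Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\alpha_0=1-\theta$. The alcove is $\Delta=\{\xi:\alpha_j(\xi)\ge0\text{ for all }j\}$. Write $K_\xi\subset G_\xi$ for the centralizers of $\exp(2\pi i\xi)$. They are connected and depend only on the open face containing $\xi$.

Let $C$ be a smooth connected complex projective curve with marked points $p_1,\dots,p_n$, $n\ge1$, and let $C^\circ$ be their complement. Fix coordinates $z_i$ centred at $p_i$, defined near pairwise disjoint closed discs $D_i=\{|z_i|\le1\}$.

### The symplectic side

A *framed flat bundle* $(F,f,\xi)$ consists of a flat $K$-bundle $F$ on $C^\circ$, a weight $\xi\in\Delta^n$, and frames $f_i$ at $z_i=1$ in which the monodromy around $p_i$ is $\exp(-2\pi i\xi_i)$. Isomorphism classes are topologized by their monodromy data. Let $P$ be the quotient by
$$f_i\sim f_ik_i,\qquad k_i\in[K_{\xi_i},K_{\xi_i}].$$
This compact space is the imploded, or master, moduli space of [HJS1]. For SU(2) it is the space of representations with weighted frames of [HJ]. It has symplectic strata, and $T^n$ acts on the frames with moment map $\mu(F,f,\xi)=\xi$.

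### The algebraic side

Let $\mathcal B$ be the stack of $G$-bundles on $C$ with $B$-reductions at the $p_i$. It is smooth and connected, with Picard group $\Lambda=\mathbb Z\oplus X^*(H)^n$. Let $L$ be the positive generator of $\operatorname{Pic}\operatorname{Bun}_G(C)$.

For $\nu=(k,\lambda)\in\Lambda$, a section $s$ of the line bundle $L_\nu$ assigns an element $s(E,e)\in L^k|_E$ to a bundle $E$ with frames $e_i$ at the $p_i$. It satisfies $s(E,eb)=\lambda(b)s(E,e)$ for $b\in B^n$. The *algebra of conformal blocks* is
$$A=\bigoplus_{\nu\in\Lambda}A_\nu,\qquad A_\nu=H^0(\mathcal B,L_\nu).$$
Define
$$\ell_{ij}(\nu)=(\lambda_i,\alpha_j^\vee)\quad(j\ge1),\qquad \ell_{i0}(\nu)=k-(\lambda_i,\theta^\vee).$$
Each $A_\nu$ is finite-dimensional, $A_0=\mathbb C$, and $A_\nu=0$ unless all $\ell_{ij}(\nu)\ge0$. For these facts see [LS], [Ku].

Grade $A$ by the level $k$ and put $X=\operatorname{Proj}A$. A point of $X$ is a homomorphism $\psi:A\to\mathbb C$ that is nonzero in some positive level, taken up to the factors $c^k$, $c\in\mathbb C^*$. The torus $H^n$ acts by $(t\psi)(s)=\lambda(t)\psi(s)$.

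### The map

Given $(F,f,\xi)$, continue $f_i$ to a multivalued flat frame. Then $e_i=f_i\,z_i^{\xi_i}$ is single-valued and holomorphic. Extend $F\times_KG$ to a bundle $E$ on $C$ by declaring $e_i$ to be a frame on $D_i$. With the convention $0^0=1$, set
$$\Phi(F,f,\xi)(s)=w_\xi(\nu)\,s(E,e),\qquad w_\xi(\nu)=\prod_{i=1}^n\prod_{j=0}^r\alpha_j(\xi_i)^{\ell_{ij}(\nu)/2},\qquad s\in A_\nu. \tag{1}$$
Here $s(E,e)$ is regarded as a number by choosing any basis of $L|_E$.

**Theorem A.** *For every $K$, every genus and every $n\ge1$:*

1. *$A$ is finitely generated, and $X$ is a normal projective variety.*
2. *Formula (1) defines a $T^n$-equivariant homeomorphism $\Phi:P\to X$.*
3. *Let $S=S_c\exp(\mathfrak s)\subset H^n$ be a subtorus, with $S_c$ compact and $\mathfrak s\subset\mathfrak a^n$. Let $\pi:\mathfrak a^n\to\mathfrak s$ be the orthogonal projection. For every rational $b\in\mathfrak s$, $\Phi$ induces a homeomorphism*
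$$(\pi\mu)^{-1}(b)/S_c\;\cong\;X/\!/_bS=\operatorname{Proj}\bigoplus_{\pi(\lambda)=kb}A_{k,\lambda}.$$

**Theorem B.** *For every simple Lie algebra and every stable pointed curve, the algebra of conformal blocks is finitely generated.*

Corollary C in §8 identifies the symplectic gluing of the spaces $P$ with a projective variety, again for every $K$.

### Previous results

Hurtubise and Jeffrey [HJ, Theorem 4.19] identified $P$ with a variety of framed parabolic sheaves for $K=\mathrm{SU}(2)$. Hurtubise, Jeffrey and Sjamaar constructed $P$ for all $K$ [HJS1]. They proved the corresponding homeomorphism for SU($N$), and indicated only a possible approach for arbitrary $K$ [HJS2]. For a *fixed* weight, the correspondence is due to Mehta–Seshadri [MS] and, for general groups, Teleman–Woodward [TW] and Balaji–Seshadri [BS].

Finite generation was proved in type A by Belkale–Gibney [BG] and Moon–Yoo [MY], and in types A and C without marked points by Wilson [Wi]. The best previous result I know is that of Zhang–Zhou [ZZ], who settled the Moon–Yoo conjecture for the classical types.

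The new results are the correspondence for arbitrary $K$, its explicit form (1) in terms of conformal blocks, and finite generation for $G_2,F_4,E_6,E_7,E_8$. The proofs are uniform in $G$. The main new ingredient is Proposition 6, an inequality comparing two flat structures of *different* weights on the same holomorphic object. The square roots in (1) are modelled on the embedding of the universal implosion in [GJS].

## 2. Preliminaries

Fix a faithful unitary representation $V$ of $K$, so that $G\subset\mathrm{SL}(V)$. Its Dynkin index $i_V$ satisfies $\operatorname{tr}(ab)=i_V(a,b)$ on $\mathfrak a$. The line bundle with fibres $\det R\Gamma(C,E(V))^{-1}$ is $L^{i_V}$ [KNR], [LS].

### Parahoric bundles

For $\xi\in\Delta$, the parahoric group $\mathcal P_\xi\subset G(\mathbb C((z)))$ consists of those $g$ for which $z^\xi gz^{-\xi}$ has no negative powers of $z$. Taking the constant term of $z^\xi gz^{-\xi}$ gives the Levi quotient
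$$\mathcal P_\xi\to G_\xi,\qquad g\mapsto\bar g,$$
which is split by $l\mapsto z^{-\xi}lz^\xi$. These data depend only on the open face containing $\xi$. The Iwahori group $I=\{g\in G(\mathbb C[[z]]):g(0)\in B\}$ is the preimage of a Borel subgroup of $G_\xi$.

For an open face $\sigma$ of $\Delta^n$, write $\mathcal P_\sigma$, $G_\sigma$, $K_\sigma$ for the products over $i$. Let $\mathcal B_\sigma$ be the stack of parahoric bundles of type $\sigma$. A point is represented by a bundle $E$ with formal frames $e_i$ at the $p_i$. An isomorphism $(E,e)\to(E',e')$ is an algebraic isomorphism $\varphi$ over $C^\circ$ such that
$$e_i'=\varphi(e_i)g_i,\qquad g=(g_i)\in\mathcal P_\sigma. \tag{2}$$

The map $\mathcal B\to\mathcal B_\sigma$ is a bundle of flag varieties of $G_\sigma$. The degree of $L_\nu$ on the Schubert line belonging to $\alpha_j$ at $p_i$ is $\ell_{ij}(\nu)$. Hence $L_\nu$ descends to $\mathcal B_\sigma$, with the same sections, for $\nu$ in
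$$\Lambda_\sigma=\{\nu:\ \ell_{ij}(\nu)=0\text{ whenever }\alpha_j(\xi_i)=0\text{ on }\sigma\}.$$
The elements $(0,\lambda)\in\Lambda_\sigma$ are the characters of $G_\sigma$.

Given an isomorphism (2), choose bases of $L|_E$ and $L|_{E'}$. The two resulting trivializations of the fibres of the $L_\nu$ differ by a character $\tau:\Lambda_\sigma\to\mathbb C^*$. Thus
$$s(E',e')=\tau(\nu)\,s(E,e)\quad(s\in A_\nu,\ \nu\in\Lambda_\sigma),\qquad \tau(0,\lambda)=\lambda(\bar g). \tag{3}$$

### Results used

**(R) Moduli of $G$-bundles** ([Ra], [KNR], [Ku]). Let $Y$ be a smooth projective curve of genus at least 2, and let $L_Y$ be the positive generator of $\operatorname{Pic}\operatorname{Bun}_G(Y)$.

- The semistable locus has a projective good quotient $M(Y)$. A power of $L_Y$ descends to an ample bundle, and the sections of its powers extend over $\operatorname{Bun}_G(Y)$.
- The closed points of the semistable locus are the polystable bundles. These are exactly the bundles that come from flat $K$-bundles.
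- A bundle is semistable, or polystable, if and only if its adjoint bundle is (see [AB] for polystability).
- An unstable bundle has a canonical parabolic reduction. The degeneration to the associated Levi bundle is Hilbert–Mumford destabilizing for $L_Y$ [He, §1].

**(L) Luna's theorem** [Lu]. Let a reductive group $J$ act on an affine variety $Z$. Let $\Gamma'\subset J$ be reductive, with normalizer $N$. Then $Z^{\Gamma'}/\!/N\to Z/\!/J$ is finite. For $x\in Z^{\Gamma'}$, the orbit $Nx$ is closed if and only if $Jx$ is closed.

**(I) Iwasawa decomposition** [PS, Ch. 8]. Let $I^+$ be the group of smooth loops in $G$ that extend holomorphically to the unit disc with $g(0)\in\exp(\mathfrak a)U$. Multiplication $LK\times I^+\to LG$ is a diffeomorphism onto the smooth loop group.

**(T) Torus GIT.** For a linearized torus action on a projective variety, each orbit $O$ has a weight polytope $Q_O$, and $\dim Q_O=\dim_{\mathbb C}O$. The polytopes of the orbits in $\overline O\setminus O$ are proper faces of $Q_O$. For rational $b$, the orbit is $b$-semistable if and only if $b\in Q_O$. It is closed in the $b$-semistable locus if and only if $b$ lies in the relative interior $Q_O^\circ$.

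We also use an elementary fact.

**(M)** *A bounded holomorphic map between flat unitary vector bundles on a compact or punctured curve is flat.* Its squared norm is bounded and subharmonic, hence constant. Its Laplacian is a positive multiple of the squared norm of the derivative.

## 3. Rational weights

We use equivariant bundles as in [TW] and [BS]. We give the argument because we need every genus and every face of the alcove.

Let $\beta\in\sigma$ be rational. Choose $d\ge2$ with all $d\beta_i\in X_*(H)$. Take the $d$-th root of a function having simple zeros at the $p_i$ and at sufficiently many other points. This gives a cyclic cover $Y\to C$ with group $\Gamma$ of order $d$, totally ramified over the $p_i$, with $Y$ of genus at least 2.

For $x=(E,e)\in\mathcal B_\sigma$, let $E_\beta$ be the pullback of $E|_{C^\circ}$, extended over $Y$ by the frames $e_iz_i^{-\beta_i}$. It is $\Gamma$-equivariant. The equivariant automorphism group of its restriction to the formal disc over $p_i$ is $z^{\beta_i}\mathcal P_{\beta_i}z^{-\beta_i}$. The local types of equivariant bundles are locally constant in families [TW, §2]. So this construction identifies $\mathcal B_\sigma$ with an open and closed substack of the stack of $\Gamma$-equivariant bundles. The local type at the additional branch points is trivial.

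Call $x$ *$\beta$-semistable* or *$\beta$-polystable* if $E_\beta$ is semistable or polystable. Let $\mathcal B_\sigma^\beta$ be the semistable locus and $\mathcal B^\beta$ its preimage in $\mathcal B$. Put $A(\beta)=\bigoplus_kA_{k,k\beta}$, summed over the $k$ for which $k\beta$ is integral.

**Proposition 1.**

(a) *A point $x$ is $\beta$-semistable if and only if some homogeneous element of $A(\beta)$ of positive level is nonzero at $x$.*

(b) *$\mathcal B_\sigma^\beta=[R'/J']$ with $R'$ of finite type and $J'$ reductive. There is a projective good quotient $M_\beta=R'/\!/J'$, to which some $L_{k,k\beta}$ descends as an ample bundle.*

(c) *The closed points of $\mathcal B^\beta_\sigma$ are the $\beta$-polystable points. Each comes from a framed flat bundle of weight $\beta$.*

*Proof.* We first show that $L_Y$ pulls back to $L_{d,d\beta}$. Take an $H$-bundle on $C$ of degree $\delta\in X_*(H)$, with local sections $t_i$ at the $p_i$. Give the induced $G$-bundle the frames $t_i\dot w_i$, where the $w_i$ are Weyl group elements. The torus $H$ acts by automorphisms of this point of $\mathcal B$. By Riemann–Roch, its weight on the fibre of $L_{k,\lambda}$ is
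$$-\Big(k\delta+\sum_i w_i\lambda_i\Big).$$
These weights, for all $\delta$ and $w_i$, determine $(k,\lambda)$. The bundle $E_\beta$ is induced from an $H$-bundle of degree $d(\delta+\sum w_i\beta_i)$, and the weight on $L_Y$ is minus this degree. This proves the claim.

(a) If $E_\beta$ is semistable, pull back a section provided by (R). If it is unstable, its canonical reduction is $\Gamma$-invariant. The destabilizing degeneration then takes place inside $\mathcal B_\sigma$, and forces all these sections to vanish at $x$.

(b) For $m\gg0$, let $R$ be the smooth variety parametrizing a semistable bundle $\tilde E$ on $Y$ together with a basis of $H^0(\tilde E(V)\otimes K_Y^m)$. Let $J$ be the general linear group that changes the basis. Then $R/\!/J=M(Y)$, and $\Gamma$ acts on $R$ commuting with $J$.

An equivariant structure on $\tilde E$ is the same as a homomorphism $\kappa:\Gamma\to J$ whose graph $\Gamma_\kappa\subset\Gamma\times J$ fixes the corresponding point of $R$. The stack of semistable equivariant bundles is therefore
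$$\coprod_{\kappa/\mathrm{conj.}}[R^{\Gamma_\kappa}/Z_J(\kappa)].$$
The centralizer $Z_J(\kappa)$ has finite index in the normalizer of $\Gamma_\kappa$ in $\Gamma\times J$. Apply (L) over affine open subsets of $M(Y)/\Gamma$. It shows that each piece has a good quotient finite over $M(Y)$. It also shows that the closed points of each piece are those with polystable underlying bundle. The stack $\mathcal B_\sigma^\beta$ is irreducible or empty, so it is open and closed in one piece. This proves (b) and the first assertion of (c).

(c) Suppose $E_\beta$ is polystable. Its flat unitary connection is unique by (M), hence $\Gamma$-invariant. It descends to a flat $G$-connection on $C^\circ$. A finite-index subgroup of the monodromy group is relatively compact, so the whole group is conjugate into $K$.

The local monodromy at $p_i$ is conjugate to $\exp(-2\pi i\beta_i)$ in $G$, hence also in $K$. Choose a flat unitary frame $f_i$ with exactly this monodromy. Both $f_i$ and $e_iz_i^{-\beta_i}$ are frames of $E_\beta$ on the formal disc over $p_i$, with the same equivariance. So $f_iz_i^{\beta_i}\in e_i\mathcal P_{\beta_i}$, as required. ∎

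## 4. Finite generation on smooth curves

Let $(E,e)$ be a bundle with formal frames and let $W\subset\operatorname{ad}E$ be a subbundle. Expand a local generator of $\det W$ at $p_i$ in the frame $e_i$, as $\sum z_i^mv_{i,m,\chi}$ with $v_{i,m,\chi}\in\bigwedge^{\operatorname{rk}W}\mathfrak g$ of weight $\chi$. For any $\xi\in\Delta^n$ put
$$\deg_\xi W=\deg W+\sum_i\min\{m+\chi(\xi_i):v_{i,m,\chi}\ne0\}. \tag{4}$$

For rational $\beta$, the $\Gamma$-invariant subbundles of $\operatorname{ad}E_\beta$ correspond to the subbundles $W$, and they have degree $d\deg_\beta W$. The Harder–Narasimhan filtration is $\Gamma$-invariant. So $(E,e)$ is $\beta$-semistable if and only if $\deg_\beta W\le0$ for all $W$.

Consider the affine functions $m+\sum_i\chi_i(\xi_i)$, where $m\in\mathbb Z$ and each $\chi_i$ is a sum of at most $\dim G$ roots. Only finitely many of them vanish somewhere on $\Delta^n$. Their signs divide $\Delta^n$ into finitely many *cells*. Each cell is the relative interior of a rational polytope and lies in one open face.

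By (4), $\deg_\xi W$ is continuous in $\xi$, and its sign (positive, zero or negative) is constant on each cell. Hence, for a cell $\mathfrak c$,
$$\mathcal B^\beta\subset\mathcal B^{\beta'}\qquad\text{for rational }\beta\in\mathfrak c,\ \beta'\in\overline{\mathfrak c}. \tag{5}$$

The next proof is the classical argument for semiample line bundles; compare [HK].

**Proposition 2.** *$A$ is a finitely generated normal domain. For rational $\beta$, evaluation of sections identifies $M_\beta$ with $\operatorname{Proj}A(\beta)$.*

*Proof.* $A$ is the ring of functions on a torus bundle over $\mathcal B$, which is a smooth connected stack. So $A$ is a normal domain. Its fraction field embeds in the function field of a smooth chart, and is therefore finitely generated.

Let $\beta\in\mathfrak c\subset\sigma$ be rational, with $\mathcal B^\beta\ne\emptyset$. Let $\beta^1,\dots,\beta^q\in\overline{\mathfrak c}$ be rational points. By (5), Proposition 1(a) and quasi-compactness, there are positive multiples $\nu_a$ of $(1,\beta^a)$ such that $A_{\nu_a}$ generates $L_{\nu_a}$ on $\mathcal B_\sigma^\beta$. The resulting maps to projective spaces factor through $M_\beta$. So $L_{\nu_a}$ descends to a line bundle $N_a$ on $M_\beta$ that is generated by $A_{\nu_a}$.

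Consider
$$\mathcal R=\bigoplus_{m\in\mathbb N^q}H^0\Big(M_\beta,\bigotimes_aN_a^{m_a}\Big).$$
This is the section ring of $\mathcal O(1)$ on $\mathbb P(\bigoplus N_a)$, and $\mathcal O(1)$ is generated by $\bigoplus A_{\nu_a}$. By Stein factorization, $\mathcal R$ is a finite module over $\operatorname{Sym}(\bigoplus A_{\nu_a})$.

A homogeneous element of $\mathcal R$ is thus a rational section on $\mathcal B$ satisfying a monic equation with regular coefficients. It is regular, because $\mathcal B$ is normal. Conversely, global sections restrict injectively to the semistable locus and descend. Hence
$$\mathcal R=\bigoplus_{m\in\mathbb N^q}A_{\sum m_a\nu_a},$$
and this ring is finitely generated.

Taking $q=1$ and $\beta^1=\beta$ gives $M_\beta=\operatorname{Proj}A(\beta)$. If $\mathcal B^\beta$ is empty, both sides are empty by Proposition 1(a).

Now, for each cell with nonempty semistable locus, take the $\beta^a$ to be its vertices. The images of the resulting finitely many rings generate a finitely generated subalgebra $A'\subset A$. By Proposition 1(a), every homogeneous element of $A$ has a power in $A'$. So $A$ lies in the integral closure of $A'$ in the finite extension $\operatorname{Frac}A$ of $\operatorname{Frac}A'$. That closure is a finite $A'$-module, so $A$ is finitely generated. ∎

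This proves Theorem A(1).

## 5. Weight polytopes and the map Φ

For a point $x\in\mathcal B_\sigma$ define
$$\begin{aligned}
S_x&=\{\nu\in\Lambda_\sigma:\text{ some }s\in A_\nu\text{ is nonzero at }x\},\\
\Lambda_x&=\{\nu\in\Lambda_\sigma:\operatorname{Aut}(x)\text{ acts trivially on }L_\nu|_x\},\\
Q_x&=\operatorname{conv}\{\lambda/k:(k,\lambda)\in S_x,\ k>0\}\subset\overline\sigma .
\end{aligned}$$
By Proposition 2, $S_x$ is a finitely generated monoid, so $Q_x$ is a rational polytope.

**Lemma 3.** *Suppose $x$ is $\beta$-polystable for some rational $\beta\in\sigma$. Then:*

(a) *$S_x$ generates the group $\Lambda_x$, and $\beta\in Q_x^\circ\subset\sigma$.*

(b) *$x$ is $\beta'$-polystable for every rational $\beta'\in Q_x^\circ$.*

*Proof.* (a) Clearly $S_x\subset\Lambda_x$. Choose $s_0$ of degree $\nu_0=(k,k\beta)$, $k>0$, that is nonzero at $x$. By Proposition 1, the locus $\{s_0\ne0\}$ is the quotient stack of an affine variety by a reductive group, and $x$ is a closed orbit.

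Let $\nu\in\Lambda_x$. Then $L_\nu$ has a nonzero invariant section on this orbit. By reductivity it extends to a section $s$ on $\{s_0\ne0\}$. This section has only finitely many polar divisors: the Harder–Narasimhan stratification gives a quasi-compact open substack of $\mathcal B$ whose complement has codimension at least 2. So $ss_0^m$ is regular for $m\gg0$, and $\nu+m\nu_0\in S_x$. Thus $S_x$ generates $\Lambda_x$.

Apply this to $-\nu$, for $\nu\in S_x$. We get $m\nu_0-\nu\in S_x$. So no proper face of the cone over $Q_x$ contains $\nu_0$, which means that $\beta\in Q_x^\circ$. Since $\beta\in\sigma$ and $Q_x\subset\overline\sigma$, we also get $Q_x^\circ\subset\sigma$.

(b) The point $x$ is $\beta'$-semistable by Proposition 1(a). Let $y$ be a $\beta'$-semistable point in its closure. Choose $s'$ nonzero at $y$, of degree $\nu'$ a positive multiple of $(1,\beta')$. Then $s'$ is also nonzero at $x$.

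Since $\beta'\in Q_x^\circ$, there are integers $a,b>0$ and a section $s''$ of degree $b\nu'-a\nu_0$ that is nonzero at $x$. After rescaling, $s_0^as''=(s')^b$ at $x$, and hence on its closure. So $s_0(y)\ne0$, and $y$ is $\beta$-semistable. Since $x$ is closed in $\mathcal B_\sigma^\beta$, we have $y\cong x$. Now apply Proposition 1(c). ∎

The next lemma handles irrational weights.

**Lemma 4.** *Let $x\in\mathcal B_\sigma$ come from a framed flat bundle whose weight $\xi$ lies in the cell $\mathfrak c\subset\sigma$. Then $x$ is $\beta$-polystable for every rational $\beta\in\mathfrak c$, and $\xi\in Q_x^\circ$.*

*Proof.* Decompose the flat unitary bundle $\operatorname{ad}E|_{C^\circ}$ into irreducible summands $W_a$. In the frame $f_i$, the projection onto $W_a$ is a constant matrix commuting with $\operatorname{Ad}\exp(2\pi i\xi_i)$. It therefore links weights $\gamma,\gamma'$ of $\mathfrak g$ only when $(\gamma-\gamma')(\xi_i)$ is an integer. In that case $(\gamma-\gamma')(\beta_i)$ is the same integer, because $\beta\in\mathfrak c$.

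So the projection has the same constant matrix in the frame $e_iz_i^{-\beta_i}$. It follows that each $W_a$ extends to a subbundle of $\operatorname{ad}E$, and that there is a corresponding equivariant splitting $\operatorname{ad}E_\beta=\bigoplus\tilde W_a$.

Let $W\subset W_a$ be a subbundle and $\omega$ a rational section of $\det W$. On $C^\circ$ minus the divisor of $\omega$, the function $\log|\omega|$ is subharmonic for the flat metric. It is harmonic exactly when $W$ is parallel. By Green's formula, its Laplacian has integral $-2\pi\deg_\xi W$. Hence $\deg_\xi W_a=0$, and $\deg_\xi W<0$ for $0\ne W\subsetneq W_a$.

The same signs hold at $\beta$. So $\tilde W_a$ has degree zero, and its nonzero proper invariant subbundles have negative degree. Its Harder–Narasimhan filtration and its socle are invariant, so it is polystable. By (R), $E_\beta$ is polystable.

By Lemma 3, all rational points of $\mathfrak c$ lie in $Q_x^\circ$. The point $\xi$ is a convex combination of them. ∎

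**Proposition 5.** *Formula (1) defines a continuous $T^n$-equivariant map $\Phi:P\to X$. The weight polytope of $\Phi(p)$ is $Q_x$, where $x\in\mathcal B_\sigma$ is the parahoric bundle underlying $p$. In particular, its relative interior contains $\mu(p)$.*

*Proof.* The factor $w_\xi(\nu)$ is multiplicative in $\nu$, and for $\xi\in\sigma$ it is nonzero exactly when $\nu\in\Lambda_\sigma$. So (1) is a ring homomorphism that is nonzero in exactly the degrees $S_x$. By Lemma 4 it is a point of $X$, with the stated polytope.

Replacing $f_i$ by $f_ik_i$, with $k_i\in[K_{\xi_i},K_{\xi_i}]$, multiplies $e_i$ by $z^{-\xi_i}k_iz^{\xi_i}$. In (3), $\tau$ is then trivial in level zero, so it has the form $c^k$. Thus $\Phi$ is well defined on $P$. Equivariance follows from $s(E,et)=\lambda(t)s(E,e)$.

The construction of $(E,e)$ makes sense for monodromy in $G$ and $\xi_i\in\operatorname{Lie}H$. It gives a holomorphic family of framed bundles over the analytic space of such data. Locally this family is induced from an algebraic versal family. Hence $s(E,e)$ is holomorphic in the data, in a local basis of $L$. Since $w_\xi(\nu)$ is continuous on $\Delta^n$, the map $\Phi$ is continuous. ∎

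## 6. Comparing different weights

The following proof combines a subharmonicity argument of the kind used in [Do] with a Kempf–Ness computation in the loop group.

**Proposition 6.** *Let $(F,f,\xi)$ and $(F',f',\xi')$ have weights in the same open face $\sigma$. Let $\varphi$ be an isomorphism between the associated points of $\mathcal B_\sigma$, with $g$ as in (2). Extend $c(\lambda)=\log|\lambda(\bar g)|$ linearly to the real span of the characters of $G_\sigma$, which contains $\xi'-\xi$. Then*
$$c(\xi'-\xi)\ge0 .$$

*Proof.* We may multiply $f$ by an element of $K_\sigma$ without changing $c$. By the Iwasawa decomposition of $G_\sigma$, we can therefore assume that each $g_i$ lies in $I^+$. Note that $g_i$ is then holomorphic near $D_i$. For $h\in I^+$, define $c_h\in\mathfrak a$ by $h(0)\in\exp(c_h)U$. Then $c(\lambda)=\sum_i(\lambda_i,c_{g_i})$.

*Step 1: a subharmonic function.* For $N\in G$ with polar decomposition $N=ue^y$, put $\rho(N)=\operatorname{tr}(y^2)/(2i_V)$. This function is smooth and $K\times K$-invariant. Differentiating $N^*N=e^{2y}$ gives
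$$d\rho=i_V^{-1}\operatorname{Re}\operatorname{tr}(yN^{-1}dN). \tag{6}$$

The function $\rho$ is plurisubharmonic. To see this, let $y_1\ge y_2\ge\cdots$ be the eigenvalues of $y$. Each $y_1+\dots+y_j=\log\|\wedge^jN\|$ is plurisubharmonic, and the full sum is zero. So $\sum a_jy_j$ is plurisubharmonic whenever $a_1\ge a_2\ge\cdots$. Finally, $\frac12\sum y_j^2$ is the supremum of $\sum a_jy_j-\frac12\sum a_j^2$ over such $a$.

In local flat unitary frames, write $f'=\varphi(f)N$. Then $N$ is holomorphic, and it is well defined up to constant left and right factors in $K$. So $\rho(N)$ is a subharmonic function on $C^\circ$. Green's formula on the complement of the discs gives
$$\sum_i\ \operatorname*{mean}_{|z_i|=1}\ \partial_r\rho(N)\le0. \tag{7}$$

*Step 2: the boundary term.* Fix $i$ and drop it from the notation. For loops in $\mathfrak g$ put
$$\langle a,b\rangle=i_V^{-1}\operatorname{mean}\operatorname{Re}\operatorname{tr}(a^*b).$$
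On the circle $z=e^{i\vartheta}$ let $\partial=-i\,d/d\vartheta$. On holomorphic functions this agrees with $z\,d/dz$ and with $\partial_r$.

Near the disc we have $N=z^\xi gz^{-\xi'}$. Write $g=ue^y$ on the circle, where $z^\xi$ and $z^{\xi'}$ are unitary. By (6),
$$\begin{aligned}
\operatorname{mean}\partial_r\rho(N)&=\langle y,\ g^{-1}\xi g+g^{-1}\partial g-\xi'\rangle\\
&=\langle y,\ u^{-1}\xi u+u^{-1}\partial u\rangle-\langle y,\xi'\rangle .
\end{aligned}\tag{8}$$
The second line uses that $\operatorname{tr}(ye^{-y}\partial e^y)=\frac12\partial\operatorname{tr}y^2$ has mean zero.

*Step 3: a lower bound for (8).* By (I), there are unique smooth paths $u_t\in LK$ and $g_t\in I^+$ with $g_t=u_te^{ty}$, for $0\le t\le1$. They run from the identity to $u$ and to $g$. Put $a_t=\dot u_tu_t^{-1}$ and $y_t=u_tyu_t^{-1}$, so that
$$\dot g_tg_t^{-1}=a_t+y_t\in\operatorname{Lie}I^+.$$

Split the Hermitian loop $y_t$ as $y^-+y^0+y^+$, according to negative affine roots, constants in $\mathfrak a$, and positive affine roots. Since $a_t$ is anti-Hermitian and $a_t+y_t\in\operatorname{Lie}I^+$, we get
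$$a_t=y^+-y^-,\qquad \tfrac{d}{dt}c_{g_t}=y^0. \tag{9}$$

For $\eta\in\Delta$ define
$$\Theta_\eta(t)=\langle y,\ u_t^{-1}\eta u_t+u_t^{-1}\partial u_t\rangle .$$
The operator $D_\eta=\partial+\operatorname{ad}\eta$ acts on $z^m\mathfrak g_\gamma$ by $m+\gamma(\eta)$. Because $\eta\in\Delta$, this number is nonnegative for positive affine roots and nonpositive for negative ones. Hence
$$\Theta_\eta'(t)=\langle y_t,D_\eta a_t\rangle=\langle y^+,D_\eta y^+\rangle-\langle y^-,D_\eta y^-\rangle\ge0 .$$

The expression (8) equals $\Theta_\xi(1)-\Theta_{\xi'}(0)$. By monotonicity and (9),
$$\Theta_\xi(1)-\Theta_{\xi'}(0)\ \ge\ \int_0^1\big(\Theta_\xi(t)-\Theta_{\xi'}(t)\big)\,dt=\int_0^1(y^0,\xi-\xi')\,dt=(c_g,\xi-\xi').$$
Sum over $i$ and apply (7). This gives $c(\xi-\xi')\le0$. ∎

**Proposition 7.** *Suppose $\Phi(p')=\exp(v)\Phi(p)$ with $p,p'\in P$ and $v\in\mathfrak a^n$. Then*
$$(\mu(p')-\mu(p),v)\ge0,$$
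*with equality only if $p=p'$. In particular, $\Phi$ is injective.*

*Proof.* Let $\xi,\xi'$ be the weights and $x,x'$ the parahoric bundles. The two image points have the same polytope $Q$. By Lemmas 3 and 4, $Q^\circ$ contains $\xi$ and $\xi'$ and lies in one open face $\sigma$.

Choose a rational $\beta\in Q^\circ$. Both $x$ and $x'$ are $\beta$-polystable by Lemma 3(b). They have the same image in $\operatorname{Proj}A(\beta)=M_\beta$. A good quotient separates closed orbits, so there is an isomorphism $\varphi:x\to x'$. Let $g$ be as in (2).

By (3) and the hypothesis, there is a constant $c_0\in\mathbb C^*$ such that
$$w_{\xi'}(\nu)\tau(\nu)=c_0^k\,e^{(\lambda,v)}w_\xi(\nu)\qquad\text{for all }\nu=(k,\lambda)\in S_x .$$
Both sides extend to characters of $\Lambda_\sigma$. By Lemma 3(a) they agree on $\Lambda_x$. In level zero this reads
$$\lambda(\bar g)=e^{(\lambda,v)}\,\frac{w_\xi(0,\lambda)}{w_{\xi'}(0,\lambda)}\qquad\text{for }(0,\lambda)\in\Lambda_x. \tag{10}$$

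Take logarithms of absolute values. The resulting linear identity holds on the real span of these $\lambda$. That span contains $\xi'-\xi$, since $\xi,\xi'\in Q$. We obtain
$$(\xi'-\xi,v)=c(\xi'-\xi)+\sum_{i,j}\frac{\alpha_j(\xi_i')-\alpha_j(\xi_i)}{|\alpha_j|^2}\,\log\frac{\alpha_j(\xi_i')}{\alpha_j(\xi_i)} .$$
Here $|\alpha_0|^2=2$, and the sum runs over the $(i,j)$ with $\alpha_j(\xi_i)>0$ on $\sigma$. The first term is nonnegative by Proposition 6. The sum is positive unless $\xi=\xi'$. This proves the inequality, and shows that equality forces $\xi=\xi'$.

Assume now that $\xi=\xi'$. Then $N=z^{\xi_i}g_iz^{-\xi_i}$ is bounded near $p_i$, so $\varphi$ is flat by (M), and $f'=\varphi(f)\bar g$. The unitary part $\varphi_u$ of $\varphi$ is an isomorphism of flat $K$-bundles. It satisfies $f'=\varphi_u(f)u$, where $u\in K_\sigma$ is the unitary part of $\bar g$. By (10), $\lambda(\bar g)$ is a positive real number, so
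$$\lambda(u)=1\qquad\text{whenever }(0,\lambda)\in\Lambda_x. \tag{11}$$

The same use of (M) shows that $\operatorname{Aut}(x)$ is the centralizer in $G$ of the monodromy group. It is therefore the complexification of the compact group $\operatorname{Aut}(F)$. Acting on the frames gives a homomorphism
$$\operatorname{Aut}(F)\to K_\sigma/[K_\sigma,K_\sigma].$$
The characters $\lambda$ that are trivial on its image are exactly those with $(0,\lambda)\in\Lambda_x$. By (11) and Pontryagin duality, the class of $u$ lies in this image. After composing $\varphi_u$ with an automorphism of $F$, we thus have $u\in[K_\sigma,K_\sigma]$. Hence $p=p'$. ∎

## 7. Proof of Theorem A

We need a topological variant of Atiyah's theorem on torus orbits [At].

**Lemma 8.** *Let a torus $S=S_c\exp(\mathfrak s)$ act on a projective variety $Z$ with a rational ample linearization, and identify $\mathfrak s$ with $\mathfrak s^*$. Let $Z'\subset Z$ be compact and $S_c$-invariant, and let $m:Z'\to\mathfrak s$ be continuous and $S_c$-invariant. Assume:*

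(i) *$m(Z'\cap O)\subset Q_O^\circ$ for every orbit $O$;*

(ii) *$(m(\psi')-m(\psi),v)>0$ whenever $\psi$ and $\psi'=\exp(v)\psi$ are distinct points of $Z'$, with $v\in\mathfrak s$;*

(iii) *for every orbit $O$, either $O\subset Z'$ or $m(Z'\cap O)$ is dense in $Q_O^\circ$.*

*Then $Z'=Z$, and $m^{-1}(b)/S_c\to Z/\!/_bS$ is a homeomorphism for every rational $b$.*

*Proof.* Let $O$ be an orbit of dimension $q$, and put $\Omega=(Z'\cap O)/S_c$. It is a closed subset of $O/S_c\cong\mathbb R^q$.

The map $m:\Omega\to Q_O^\circ\cong\mathbb R^q$ is injective by (ii). It is also proper. Indeed, $Z'\cap\overline O$ is compact, and by (i) and (T) its points outside $O$ map to the boundary of $Q_O$.

So $\Omega$ has two closed embeddings into $\mathbb R^q$. By (iii), one of them is surjective. By invariance of domain, the other has open image, and so it is surjective too. Thus $O\subset Z'$, and $m:O/S_c\to Q_O^\circ$ is a bijection.

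By (T), $m^{-1}(b)$ meets exactly the orbits that are closed in the $b$-semistable locus, and it meets each in one $S_c$-orbit. So $m^{-1}(b)/S_c\to Z/\!/_bS$ is a continuous bijection from a compact space to a Hausdorff space. ∎

*Proof of Theorem A(2).* By Propositions 5 and 7, $\Phi$ embeds the compact space $P$ in $X$. The same propositions give (i) and (ii) for $S=H^n$, $Z'=\Phi(P)$ and $m=\mu\circ\Phi^{-1}$.

To check (iii), let $O\subset X$ be an orbit and let $\beta\in Q_O^\circ$ be rational. Then $O$ determines a point of
$$X/\!/_\beta H^n=\operatorname{Proj}A(\beta)=M_\beta.$$
By Proposition 1(c), this point is also the image of some $\Phi(p)$ with $\mu(p)=\beta$. By (T) and Proposition 5, both $O$ and the orbit of $\Phi(p)$ are closed in the $\beta$-semistable locus. So they coincide. Hence $m(Z'\cap O)$ contains every rational point of $Q_O^\circ$. Lemma 8 now gives $\Phi(P)=X$. ∎

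*Proof of Theorem A(3).* The weight polytopes for the subtorus $S$ are the images under $\pi$ of those for $H^n$. A linear map sends the relative interior of a polytope onto the relative interior of its image. So (i) and (ii) hold for $\pi\circ\mu\circ\Phi^{-1}$. Apply Lemma 8 with $Z'=Z=X$. ∎

**Remark.** The proof describes $X$ as a space of framed objects. Its $H^n$-orbits correspond to pairs $(\sigma,x)$, where $x\in\mathcal B_\sigma$ is polystable for some rational weight in $\sigma$. By Lemma 3(a), the orbit is the torsor of framings of $x$ under $G_\sigma/[G_\sigma,G_\sigma]$, modulo $\operatorname{Aut}(x)$. Parahoric bundles on the faces $\alpha_0=0$ take the place of the sheaves with torsion in [HJ].

## 8. Nodal curves and gluing

Let $C_0$ be a singular stable pointed curve. Let $C_v$ be the components of its normalization, marked also at the preimages of the nodes. Write $P_v$ and $X_v$ for their moduli spaces. The Segre product
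$$\tilde A=\bigoplus_k\bigotimes_vA(C_v)_k$$
is finitely generated by Proposition 2, and $\operatorname{Proj}\tilde A=\prod X_v$.

Let $w_0$ be the longest Weyl group element. For each node, with preimages $q,q'$, let a copy of $H$ act at $(q,q')$ through $t\mapsto(t,w_0t)$. Let $S$ be the product of these tori. Then $\tilde A^S$ is the part of $\tilde A$ in which $\lambda_{q'}=-w_0\lambda_q$ at every node.

We use Manon's multiplicative form of the factorization theorem [Ma]. It states that the algebra of conformal blocks $A(C_0)$ has an increasing exhaustive filtration, indexed by $\mathbb N$ and defined by the heights of the weights at the nodes, such that
$$\operatorname{gr}A(C_0)\cong\tilde A^S .$$

*Proof of Theorem B.* For a singular curve, $\tilde A^S$ is finitely generated because $S$ is a torus. Lifts of its homogeneous generators generate $A(C_0)$. A smooth curve with marked points is covered by Proposition 2. For a smooth curve without marked points, the algebra is the $H$-invariant part of the algebra with one marked point. ∎

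The symplectic gluing of the spaces $P_v$, as in [HJ, §3], is
$$P(C_0)=\Big\{p\in\prod_vP_v:\ \xi_{q'}=-w_0\xi_q\text{ at every node}\Big\}\Big/S_c .$$

**Corollary C.** *For every $K$, the maps (1) induce a homeomorphism from $P(C_0)$ onto the normal projective variety $\operatorname{Proj}\operatorname{gr}A(C_0)$.*

*Proof.* Conditions (i) and (ii) of Lemma 8 pass to products and to subtori. Apply the lemma to the action of $S$ on $\prod X_v\cong\prod P_v$, with $b=0$. Normality passes to products and to torus quotients. ∎

Thus the limit of Manon's degeneration is the symplectic gluing of imploded spaces, for every simple group. For SU(2) and a trinion decomposition, this space is the toric variety of [HJ]. For SU($N$), a degeneration to the glued space was constructed by a different method in [BH].
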